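# Strong factorization by edge subdivisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two triangulations of a polyhedron have a common refinement obtained from each by subdividing edges only. This settles a conjecture of Lutz and Nevo and strengthens the theorem of Adiprasito and Pak on common stellar subdivisions. The subdivisions can be chosen to avoid a common full subcomplex. We also prove, in every dimension, the local game form of Oda's strong factorization conjecture posed by Karu.

## 1. Introduction

An *edge subdivision* inserts a vertex in an edge and cuts every simplex containing that edge in two. It is the simplest stellar subdivision. Alexander [Al] proved that PL homeomorphic finite complexes are connected by edge subdivisions and their inverses. Lutz and Nevo [LN] showed that two flag complexes can be so connected through flag complexes. They also conjectured that all the subdivisions can be made to precede all the inverses.

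**Conjecture (Lutz–Nevo).** Two simplicial complexes are PL homeomorphic if and only if they have a common refinement by a sequence of edge subdivisions from each of them.

The best previous result is due to Adiprasito and Pak [AP]: two triangulations of a polyhedron have a common iterated *stellar* subdivision. This was Alexander's conjecture. Their construction also subdivides faces of higher dimension. Expressing such a step by edge moves requires inverse moves, so the Lutz–Nevo conjecture is not a formal consequence.

We work with finite simplicial fans. Geometric simplicial complexes are included by taking cones. An *edge* of a fan is a two-dimensional cone. A subfan $D$ is *full* if it contains every cone whose rays all lie in $D$.

**Theorem A.** *Let $A$ and $B$ be simplicial fans with the same support. Let $D$ be a common subfan, possibly $\{0\}$, that is full in both. Then some fan is obtained from both $A$ and $B$ by edge subdivisions, none of them at an edge of $D$. If $A$ and $B$ are rational, all the subdivisions can be taken rational.*

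Fullness cannot be dropped: compare a triangle with its stellar subdivision at an interior point, and take $D$ to be the boundary.

**Corollary 1.** *The Lutz–Nevo conjecture holds. More precisely, every PL homeomorphism of finite complexes becomes a simplicial isomorphism after edge subdivisions of its source and target. If both complexes are flag, so are all the intermediate ones.*

**Corollary 2.** *Every proper birational toric map of simplicial toric varieties factors as a sequence of weighted blowups followed by a sequence of weighted blowdowns, all with centers of codimension two. If centers of any codimension are allowed, they can be chosen disjoint from a given invariant open set on which the map is an isomorphism.*

Oda's strong factorization conjecture asks for a common refinement of two smooth fans by *unweighted* blowups. Its weak form is due to Morelli [Mo] and Włodarczyk [Wł]. Tschinkel and Zhang [TZ] recently proved it in dimension three. In higher dimension, Karu [Ka], extending Christensen [Ch], proved a local version along a fixed valuation.

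Karu also posed a stronger local problem, to which his proof does not extend [Ka, Remark 0.3]. Two smooth cones are given. In each turn, the first player makes a smooth star subdivision of one of them, and the second player chooses which piece to keep. The first player wins when the cones are equal or have disjoint interiors. If the second player could hold out forever, Oda's conjecture would be false.

Call a cone *basic* if it is generated by a lattice basis. Its *halves* along an edge $ab$ are obtained by substituting $a+b$ for $a$ or for $b$. Write $\sigma\succeq\rho$ if $\rho$ is obtained from $\sigma$ by passing to a half finitely many times. A *dissection* of $\tau$ is obtained from $\{\tau\}$ by finitely many replacements of a piece by its two halves. It need not be a fan.

**Theorem B.** *For basic cones $\sigma,\tau$ in a lattice of any rank, $\tau$ has a dissection in which every piece $\rho$ satisfies $\sigma\succeq\rho$ or has interior disjoint from $\sigma$. Consequently, the first player always wins Karu's game.*

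In dimension three the game follows from [TZ]; the higher-dimensional cases are new. We do not prove Oda's conjecture itself in dimension at least four.

**Method.** Feichtner and Müller [FM] showed that adding one element to a building set is one stellar subdivision of the nested set fan, centered at the factors of that element. By adding elements with two factors, one reaches the barycentric subdivision through edge subdivisions. Our main observation is that, for a regular fan and any given direction, the barycentric subdivision splits into an ordered sequence of conical layers. These layers can be aligned with the direction one at a time, by induction on dimension.

The plan of aligning a triangulation with a projection and then peeling it comes from [AP]. Ordering cones along a direction goes back to [Mo]. Theorem B is proved separately, by bounding the coordinates of a fixed vector as in [Ch, Ka, TZ].

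## 2. Preliminaries

We choose a generator on each ray and identify a cone with its set of generators. Subdividing the edge $ab$ at an interior point $p$ replaces each cone containing $ab$ by the two cones obtained by substituting $p$ for $a$ or for $b$. We use the following notation.

- $\Delta\to\Delta'$ means that $\Delta'$ is obtained from $\Delta$ by finitely many edge subdivisions.
- $\Delta|_X$ is the subfan of cones contained in $X$.
- $u*T$ consists of the cones $\tau$ and $\tau\cup\{u\}$, for $\tau\in T$.
- $\Delta/u$ is the fan formed by the images modulo $\mathbb Ru$ of the cones of $\Delta$ containing $u$.

A sequence of edge subdivisions restricts to any subfan, and a sequence on a subfan extends to the whole fan. Subdividing an edge that does not contain $u$ turns a subfan $u*T$ into $u*T'$, where $T'$ is the induced subdivision of $T$. All constructions in Sections 2–4 can be carried out over $\mathbb Q$ when the input is rational.

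**Lemma 1.** *Given a fan $\Delta$ and finitely many linear forms, there is $\Delta\to\Delta'$ such that none of the forms changes sign on a cone of $\Delta'$. In particular, $\Delta'$ can be made to refine any given fan with the same support, or to contain given rays of $|\Delta|$.*

*Proof.* For each form in turn, subdivide every edge on which it changes sign, at a point where it vanishes. This creates no new such edge. For the last sentence, use forms that define the given cones. ∎

A *wall* is a cone of codimension one. A complete fan is *regular* if some continuous conewise linear function $f$ is strictly convex across every wall. Let $f_\sigma$ be the linear form that agrees with $f$ on a maximal cone $\sigma$. Then, by [CLS, §6.1],

$$f_\sigma(a)<f(a)\quad\text{for every generator }a\notin\sigma. \tag{1}$$

The next lemma is standard; compare [AI].

**Lemma 2.** *Edge subdivisions preserve regularity. For every complete fan $\Delta$ there is $\Delta\to\Delta'$ with $\Delta'$ regular.*

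*Proof.* After an edge subdivision at $p$, lower the value of $f$ at $p$ slightly. This keeps strict convexity wherever it held, and creates it across the walls that cut old maximal cones. The first claim follows.

For the second, apply Lemma 1 to forms $\ell_i$ defining the hyperplanes spanned by the walls of $\Delta$. Starting from the zero function, the same lowering procedure gives a function $g$ that is strictly convex across every wall of $\Delta'$ not contained in a wall of $\Delta$. For large $K$, the function $g+K\sum|\ell_i|$ is strictly convex across all walls. ∎

The barycentric subdivision $\operatorname{sd}\Delta$ has a generator $b_F=\sum_{a\in F}a$ for each nonzero cone $F$. Its cones correspond to chains. The combinatorial form of the next lemma appears in [LN]. We derive the geometric form from [FM].

**Lemma 3.** $\Delta\to\operatorname{sd}\Delta$.

*Proof.* A *building set* in the face poset of $\Delta$ is a family $\mathcal G$ of nonzero cones such that, for every cone $X$, the maximal members of $\mathcal G$ contained in $X$ partition $X$. These members are the *factors* of $X$.

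We use [FM, Theorem 4.2 and its proof], transported to $|\Delta|$ by sending the standard basis vectors to the generators of $\Delta$. Each building set $\mathcal G$ has a nested set fan $\Sigma(\mathcal G)$, with generators $b_G$ for $G\in\mathcal G$. The family of rays gives $\Delta$, and the family of all nonzero cones gives $\operatorname{sd}\Delta$. If $\mathcal H$ and $\mathcal H\sqcup\{G\}$ are building sets, then $\Sigma(\mathcal H\sqcup\{G\})$ is the stellar subdivision of $\Sigma(\mathcal H)$ at $b_G$. Its center is spanned by the $b_F$ for the $\mathcal H$-factors $F$ of $G$.

Number the rays and write each cone as an increasing word. Order the words of length at least two lexicographically, with a word preceding its extensions. Add them to the family of rays in this order.

If $F$ precedes $G$, then $F\cup G$ equals or precedes $G$. So at each stage, every cone contains at most one maximal member that is not a ray. Hence each stage is a building set.

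A proper subword of $G$ precedes $G$ only if it is a prefix. So when $G$ is added it has exactly two factors, $G\setminus\{\max G\}$ and $\{\max G\}$. Every step is therefore an edge subdivision. ∎

## 3. Straightening a fan

Fix a nonzero vector $v$ in an $n$-dimensional space $V$, and let $\pi:V\to V/\mathbb Rv$ be the projection. For an $n$-dimensional cone $\sigma$, write
$$v=\sum_{a\in\sigma}w_a\,a .$$
We call $w_a$ the *weight* of $a$ in $\sigma$, and put $\sigma^+=\{a:w_a>0\}$.

The cone $\sigma$ is *straight* if it has at most one positive and at most one negative weight. Equivalently, some generator is parallel to $v$, or two suitably scaled generators differ by a multiple of $v$. A pure $n$-dimensional fan is straight if all its maximal cones are.

In a regular fan, define the *time* of a maximal cone by $t(\sigma)=f_\sigma(v)$.

**Lemma 4.** *Let $\sigma,\sigma'$ be maximal cones of a regular fan, with $\sigma^+\subseteq\sigma'$. Then $t(\sigma')\ge t(\sigma)$. Equality holds exactly when $v$ has the same expansion in both cones, zero terms omitted.*

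*Proof.* We have
$$t(\sigma')-t(\sigma)=\sum_{a\in\sigma\setminus\sigma'}w_a\bigl(f_{\sigma'}(a)-f(a)\bigr).$$
In each term $w_a\le0$, and the second factor is negative by (1). ∎

**Lemma 5 (lifting).** *Let $R$ be a straight fan, let $E\subset V/\mathbb Rv$ be a two-dimensional cone, and let $q$ lie in its relative interior. Subdivide, in any order, every edge $e$ of $R$ with $\pi(e)=E$, at its point over $q$. The result is straight.*

*Proof.* Consider one maximal cone. If the edges concerned contain no generator of nonzero weight, the expansion of $v$ survives in every piece.

Otherwise the cone has two generators $a,a'$ of nonzero weight, and the edges concerned are $ab$ and $a'b$ for some $b$. Suppose $ab$ is subdivided first, at $p$, and then $a'b$ at $p'$. The face $\{a,a',b\}$ is replaced by
$$\{a,a',p\},\qquad\{a',p,p'\},\qquad\{b,p,p'\}.$$
Since $p-p'$ is parallel to $v$, all three resulting maximal cones are straight. ∎

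**Lemma 6 (layers).** *Let $\Delta$ be a regular complete fan in which $v$ and $-v$ span rays. Then $\operatorname{sd}\Delta$ is a union of pure $n$-dimensional subfans $P_0,P_1,\dots,P_r$, where $P_0$ is straight and $P_j=u_j*T_j$ for $j\ge1$, such that:*

1. *$u_j$ has positive weight in every maximal cone of $P_j$;*
2. *$u_j\notin|P_i|$ for $i<j$;*
3. *$\pi$ is injective on $|T_j|$.*

*Proof.* A maximal cone of $\operatorname{sd}\Delta$ corresponds to a maximal cone $\sigma\in\Delta$ with an ordering $a_1,\dots,a_n$ of its generators. Write $w_i=w_{a_i}$ and $w_{n+1}=0$. The generator $a_1+\dots+a_i$ then has weight $w_i-w_{i+1}$.

If $\sigma^+=\emptyset$, then $-v\in\sigma$, so $-v$ spans a ray of $\sigma$. Exactly one $w_i$ is then nonzero, and the barycentric cones in $\sigma$ are straight. Let these cones generate $P_0$.

Otherwise, let $F=\{a_1,\dots,a_i\}$ be the shortest initial segment containing $\sigma^+$, and call $b_F$ the *apex* of the barycentric cone. Since $w_i>0\ge w_{i+1}$, the apex has positive weight. The cones with apex $b_F$ generate a subfan $b_F*T_F$. These subfans are the layers, and (1) holds.

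By Lemma 4, all maximal cones $\sigma$ with $\sigma^+\subseteq F\subseteq\sigma$ have the same time, which we denote $t(F)$, and the same expansion of $v$. Order the layers by increasing $t(F)$, breaking ties by decreasing cardinality of $F$ and then arbitrarily.

To prove (2), fix such $F$ and $\sigma$. Suppose that $b_F$ is a generator of a barycentric cone inside a maximal cone $\sigma'$. Then $\sigma^+\subseteq F\subseteq\sigma'$, so $t(\sigma')\ge t(\sigma)$. If $(\sigma')^+$ were empty, Lemma 4 would also give the reverse inequality, and hence $\sigma^+=\emptyset$, which is false. So that barycentric cone has an apex $b_G$, with $t(G)\ge t(F)$. In the case of equality, $F$ is an initial segment containing $(\sigma')^+=\sigma^+$, so $G\subseteq F$. In either case the layer of $G$ does not precede that of $F$.

To prove (3), let $y_a$ be the coefficient of $a$ when $y\in V$ is expanded in a cone of $\Delta$ containing $y$. Put $y_a=0$ for the other generators of $\Delta$. A barycentric cone is given by $y_{a_1}\ge\dots\ge y_{a_n}\ge0$. Hence every $y\in|T_F|$ satisfies
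$$\min_{a\in\sigma^+}y_a=\max_{a\notin F}y_a. \tag{2}$$
Suppose that $x$ and $y=x+sv$ both lie in $|T_F|$, with $s>0$. Each lies in a cone containing all the generators of nonzero weight. So both sides of
$$x+s\sum_{w_a>0}w_aa=y+s\sum_{w_a<0}|w_a|a$$
are nonnegative expansions in cones of $\Delta$, and therefore $y_a=x_a+sw_a$ for all $a$. In passing from $x$ to $y$, the left side of equation (2) strictly increases and the right side does not increase. This is a contradiction. ∎

**Lemma 7 (one layer).** *Let $u*T$ be a pure $n$-dimensional subfan of a fan in which $v$ spans a ray, with $u$ not parallel to $v$. Assume that $u$ has positive weight in every maximal cone of $u*T$. Assume also that the image of $T$ in $V/\mathbb Ru$ is a subfan of a regular complete fan $\Theta$ that is straight for the image $\bar v$ of $v$. Then $u*T$ can be made straight by subdividing only edges that contain $u$.*

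*Proof.* In each maximal cone of $u*T$ we have
$$v=\gamma u+\alpha a-\beta a',\qquad\gamma>0,\quad\alpha,\beta\ge0,$$
where terms with zero coefficient are absent. We cannot have $\beta=0$, because $v$ spans a ray different from that of $u$. If $\alpha=0$, the cone is already straight. Otherwise call $(a,a')$ a *pair*. A cone contains at most one pair.

Rescale the generators of $T$ so that those projecting to the same ray in $V/\langle u,v\rangle$ have the same image. List the distinct pairs as $(a_k,a'_k)$, with times $t_1\ge t_2\ge\cdots$ computed in $\Theta$. Then
$$a_k-a'_k=c_kv-d_ku,\qquad c_k,d_k>0 .$$
We claim:

$(*)$ *A maximal cone of $T$ containing $a_i$ contains a pair with index $j\le i$.*

Indeed, by Lemma 4 in $\Theta$, either the cone contains pair $i$ or its time exceeds $t_i$. A cone with $\alpha=0$ has the least possible time, again by Lemma 4. So in the second case the cone contains a pair $j$ with $t_j>t_i$.

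By $(*)$, the $a_i$ are distinct, and $a'_j=a_i$ implies $j<i$. Draw an arrow from $a_j$ to $a'_j$ for each $j$. Let $U_k$ be the set of generators from which a directed path, possibly trivial, leads to $a_k$. Indices increase along paths, so:

- $U_k\subseteq\{a_1,\dots,a_k\}$, and $U_k$ contains $a_k$ but not $a'_k$;
- for $j<k$, the set $U_k$ contains both members of pair $j$ or neither;
- for $j>k$, it contains neither;
- all members of $U_k$ have the same image in $V/\langle u,v\rangle$.

To *raise* $x$ by $d>0$ means to subdivide the edge $ux$ at $x+du$. Each maximal cone $\tau\cup\{u\}$ with $x\in\tau$ then sheds the cone $\tau\cup\{x+du\}$. The shed cone does not contain $u$ and is never subdivided again. In the remaining cone, $x$ is replaced by $x+du$, which inherits the name $x$. The image of $T$ modulo $u$ is unchanged.

In rounds $k=1,2,\dots$, raise the members of $U_k$ by $d_k$, one at a time. Call a pair *level* if its current difference is parallel to $v$. After round $k$, pairs $1,\dots,k$ are level and the later pairs are unchanged. Cones with $\alpha=0$ are never touched, by $(*)$. So at the end, every maximal cone containing $u$ is straight.

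It remains to check a cone shed from $\tau\cup\{u\}$ when $x\in U_k$ is raised. By $(*)$, $\tau$ contains a pair $j\le k$.

Suppose first that $x$ is not in this pair. Then neither member of the pair lies in $U_k$, since otherwise $u,x,a_j,a'_j$ would be linearly dependent. So $j<k$, and the pair is level throughout the round.

Suppose next that $x$ is in the pair. If $j=k$, the pair is level just after the raising. If $j<k$, it is level just before or just after, according as $x$ is the first or the second of its members to be raised.

The shed cone contains both the old and the new $x$. So in all cases it contains two generators whose difference is parallel to $v$, and it is straight. ∎

**Theorem 8.** *For every complete fan $\Delta$ in $V$ and every $v\ne0$, there is $\Delta\to\Delta'$ with $\Delta'$ regular and straight.*

*Proof.* We use induction on $n$, the case $n=1$ being trivial. By Lemmas 1 and 2, assume that $\Delta$ is regular and that $\pm v$ span rays. Both properties persist under edge subdivisions. Pass to $\operatorname{sd}\Delta$ by Lemma 3, and take the layers of Lemma 6.

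We treat the layers in order. Before layer $j$, we maintain two conditions:

- the current subdivision $R$ of $P_0\cup\dots\cup P_{j-1}$ is straight;
- for each $i\ge j$, the current subdivision of $P_i$ is the join of $u_i$ with a subdivision of $T_i$.

While treating layer $j$ we subdivide only edges inside $|P_0|\cup\dots\cup|P_j|$. By Lemma 6(2), this preserves the second condition for $i>j$.

Write the current layer as $u*T$. If $u$ is parallel to $v$, the layer is already straight. Otherwise, apply the induction hypothesis to the quotient of the current complete fan by $u$, with direction $\bar v$. This gives a sequence of edge subdivisions ending in a regular straight fan $\Theta$. Restrict this sequence to the image of $T$ and regard it as a sequence on $T$.

Suppose a step subdivides an edge $e$ of $T$ at $p$. By Lemma 6(3), the cone $\pi(e)$ is two-dimensional and is the image of no other edge of $T$. Perform the step, and also subdivide all other edges of $R$ with image $\pi(e)$ at their points over $\pi(p)$. By Lemma 5, $R$ remains straight. The additional edges neither contain $u$ nor lie in $T$, so they do not affect the layer.

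Subdividing $T$ does not change the weight of $u$. So after the whole sequence, Lemma 7 applies and straightens the layer. It leaves $R$ untouched, since $u\notin|R|$. This restores both conditions for $j+1$. ∎

## 4. Proof of Theorem A and its corollaries

**Proposition 9.** *If the support of a fan $\Gamma$ is a simplicial cone $\sigma$, there is $\Gamma'$ with $\Gamma\to\Gamma'$ and $\sigma\to\Gamma'$.*

*Proof.* We use induction on $n=\dim\sigma$ and work in the span of $\sigma$. The case $n\le1$ is trivial. Let $v$ be a generator of $\sigma$ and $\phi$ the opposite facet. Complete $\Gamma$ by joining its boundary to the negative of the sum of the generators of $\sigma$. Theorem 8 gives a regular straight fan $\Delta$ with $\Gamma\to\Delta|_\sigma$.

By induction, $\Delta|_\phi$ and $\phi$ have a common refinement by edge subdivisions. Since $\pi$ is injective on $\phi$, Lemma 5 lifts the required steps to $\Delta$ while keeping it straight. So we may assume that $Q=\Delta|_\phi$ satisfies $\phi\to Q$. Then $\sigma\to v*Q$, and it remains to prove $v*Q\to\Delta|_\sigma$.

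Fix a maximal cone $\tau_0$ of $Q$. Given a wall $\tau_i$ transverse to $v$, let $\sigma_i=\tau_i\cup\{a_i\}$ be the maximal cone of $\Delta$ on the side toward which $v$ points. Then $\sigma_i^+=\{a_i\}$. If $a_i$ is parallel to $v$, stop.

Otherwise, $a_i$ is a positive combination of $v$ and some $a'_i\in\tau_i$. Put $\tau_{i+1}=\sigma_i\setminus\{a'_i\}$. Subdividing the edge $va'_i$ of the cone $\tau_i\cup\{v\}$ at $a_i$ gives exactly $\sigma_i$ and $\tau_{i+1}\cup\{v\}$.

The next cone $\sigma_{i+1}$ contains $a_i$ but not $a'_i$. So $t(\sigma_{i+1})>t(\sigma_i)$ by Lemma 4, and the process stops. The same lemma shows that $t(\sigma_i)$ equals
$$t(a_i):=\min\{t(\sigma'):\sigma'\in\Delta\text{ maximal},\ a_i\in\sigma'\}.$$

Thus the restriction of $\Delta$ to $\tau_0\cup\{v\}$ arises by edge subdivisions that insert its new generators $a$ in strictly increasing order of $t(a)$. This order does not depend on $\tau_0$. Inserting all the new generators into $v*Q$ in this order, with ties broken arbitrarily, gives $\Delta|_\sigma$. ∎

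**Proof of Theorem A for $D=\{0\}$.** By Lemma 1, assume that $B$ refines $A$. Sending the generators of $A$ to standard basis vectors identifies $A$ with a subfan of an orthant, linearly on each cone. Extend $B$ to a subdivision $\Gamma$ of the orthant as follows. In order of increasing dimension, subdivide each face not in $A$ by joining an interior ray to its already subdivided boundary. Now apply Proposition 9 and restrict both sequences to $|A|$. ∎

**Proof of Theorem A in general.** We use induction on the ambient dimension, the case of dimension at most one being trivial. Subdividing an edge outside $D$ keeps $D$ full.

Let $c$ be a generator of $D$. The fans $A/c$ and $B/c$ have the same support, and $D/c$ is full in both. Apply the induction hypothesis, and lift the steps to edges in the links of $c$. By fullness, these edges are not in $D$. We may therefore assume $A/c=B/c$.

Each ray of this quotient outside $D/c$ comes from edges $ca\in A$ and $cb\in B$, which overlap near $c$. Subdivide both at a common interior point $p_a$. After this is done for all such rays, the closed stars of $c$ coincide.

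The union $D'$ of $D$ with this closed star is again full in both fans. Indeed, consider a cone whose generators all lie in $D'$. If none is a new point $p_a$, the cone lies in $D$. Otherwise it is contained in a former cone $\rho\cup\{c\}$. Its generators are then among $c$, the generators of $\rho$ in $D$, and the new points corresponding to the other generators of $\rho$. These span a cone of the new star.

Repeat this for each generator of the original $D$, always protecting the enlarged subfan. Afterwards, every cone having a generator in the original $D$ is common to $A$ and $B$.

The cones with no generator in the original $D$ form subfans $A^\circ$ and $B^\circ$ with equal support. By the case already proved, $A^\circ\to Z$ and $B^\circ\to Z$ for some $Z$. Extend these sequences to $A$ and $B$. Every other cone has the form $\delta\cup\rho$, with $\delta\in D$ and $\rho\in A^\circ\cap B^\circ$. On both sides it becomes the join of $\delta$ with $Z|_\rho$. So the two results agree. ∎

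**Proof of Corollary 1.** Let $h:|A|\to|B|$ be a PL homeomorphism. Choose a subdivision $A_1$ of $A$ that $h$ maps simplicially onto a subdivision of $B$. Theorem A gives $A\to A_2$ and $A_1\to A_2$. Then $h(A_2)$ is a subdivision of $B$, and Theorem A gives $h(A_2)\to B_2$ and $B\to B_2$.

Since $h$ is linear on the simplices of $A_2$, we get $A\to A_2\to h^{-1}(B_2)$, as required. The converse direction of the conjecture is immediate, and edge subdivisions preserve flagness [LN]. ∎

**Proof of Corollary 2.** A rational edge subdivision is a weighted blowup of an orbit closure of codimension two. This gives the first claim.

For the second, let $D$ be the common subfan corresponding to the open set. In each fan, repeatedly make a stellar subdivision at a cone outside $D$ whose rays all lie in $D$. Each step reduces the number of such cones, so $D$ becomes full. Now apply Theorem A. ∎

## 5. Proof of Theorem B

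All generators are now primitive vectors in a lattice $N$ of rank $n$. An edge subdivision is *ordinary* if it inserts $a+b$ in the edge $ab$. Weights are taken with respect to a primitive vector $v$. When $a+b$ is substituted for $a$, it receives weight $w_a$, and the weight of $b$ becomes $w_b-w_a$.

**Lemma 10** (De Concini–Procesi [DP]). *For a smooth fan and integral forms, the first statement of Lemma 1 holds with ordinary edge subdivisions.*

*Proof.* Among the edges with $\ell(a)>0>\ell(b)$, subdivide one maximizing $\ell(a)-\ell(b)$. Every new edge on which $\ell$ changes sign has a smaller difference. So the process terminates. ∎

The next lemma is a single-cone analogue, valid in all dimensions, of [TZ, Proposition 12].

**Lemma 11.** *Let $\ell$ be an integral form with $\ell(v)=C\ge2$. Consider a basic cone whose weights all have absolute value less than $C$. It has a dissection such that, on every piece, $\ell$ does not change sign and the generators in $\ker\ell$ have weights of absolute value less than $C$.*

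*Proof.* Suppose $\ell$ changes sign. Call a generator *extreme* if it maximizes or minimizes $\ell$ among the generators. Choose a maximizer $a$ and a minimizer $b$ with $|w_a-w_b|$ as small as possible. We use lexicographic induction on
$$\bigl(\ell(a)-\ell(b),\ \ \text{the number of extreme generators},\ \ |w_a-w_b|\bigr).$$
In each step below, the value of $\ell$ on the new generator lies strictly between $\ell(b)$ and $\ell(a)$. Hence replacing an extreme generator lowers the triple.

If $|w_a-w_b|<C$, halve along $ab$ and apply induction. Otherwise $w_a$ and $w_b$ are nonzero with opposite signs. Put $\varepsilon=\operatorname{sign}w_a$. Then
$$\varepsilon w_a\ell(a)+\varepsilon w_b\ell(b)\ \ge\ |w_a-w_b|\ \ge\ C\ \ge\ \varepsilon\ell(v)=\sum_d\varepsilon w_d\ell(d). \tag{3}$$

Suppose some generator $d$ has $\varepsilon w_d\ell(d)<0$. If $\ell(d)<0$, then $w_d$ has the sign of $w_a$. Halving along $ad$ therefore keeps all weights below $C$ in absolute value. One half loses $a$. In the other, $|w_a-w_b|$ decreases by $|w_d|$. Induction applies to both. If $\ell(d)>0$, halve along $bd$ and argue in the same way.

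If there is no such $d$, equality holds throughout (3). So $\ell(a)=1$, $\ell(b)=-1$, and $w_d\ell(d)=0$ for every other $d$. Any other $d$ with $\ell(d)\ne0$ would be extreme and have weight zero, contradicting the choice of $a,b$. Thus $\ell$ vanishes on all the other generators, and halving along $ab$ gives the required dissection. ∎

**Lemma 12.** *Let $\rho\subseteq\sigma'$ be basic cones with a common generator $a$. If their images in $N/\mathbb Za$ satisfy $\bar\sigma'\succeq\bar\rho$, then $\sigma'\succeq\rho$.*

*Proof.* Lift the halvings to the facet of $\sigma'$ opposite $a$. This gives $\sigma'\succeq\{a,b_2,\dots,b_n\}$, with the $b_i$ in that facet. The generators of $\rho$ are $a$ and vectors $b_i+k_ia$. The integers $k_i$ are nonnegative because $\rho\subseteq\sigma'$. Further halvings along edges containing $a$ therefore reach $\rho$. ∎

We now prove Theorem B by induction on $n$. The case $n=1$ is trivial. Applying the induction hypothesis repeatedly gives:

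**(H)** *In rank less than $n$, if a basic cone is covered by finitely many basic cones $\sigma_i$, it has a dissection in which every piece $\rho$ satisfies $\sigma_i\succeq\rho$ for some $i$.*

Fix $\sigma$, and call $\tau$ *good* if it has a dissection as in Theorem B. A cone with a dissection into good cones is good. By Lemma 10, it suffices to treat $\tau\subseteq\sigma$.

**Star criterion.** *Let $\Sigma$ be obtained from $\sigma$ by ordinary edge subdivisions. Suppose $a$ is a generator of both $\tau$ and $\Sigma$, and $\tau$ lies in the closed star of $a$ in $\Sigma$. Then $\tau$ is good.*

To see this, apply (H) in $N/\mathbb Za$ and lift the halvings to edges of $\tau$ not containing $a$. Each piece $\rho$ satisfies $\bar\sigma'\succeq\bar\rho$ for some maximal cone $\sigma'$ of the star. The part of the star lying over $\bar\sigma'$ is exactly $\sigma'$, so $\rho\subseteq\sigma'$. Lemma 12 gives $\sigma\succeq\sigma'\succeq\rho$.

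Take $v$ to be a generator of $\sigma$. The *complexity* of $\tau$ is the pair $(C,m)$, where $C$ is the largest absolute value of its weights and $m$ is the number of generators attaining it. We use a second, lexicographic, induction on complexity.

If two generators both have weight $C$, or both have weight $-C$, halving along their edge lowers $m$. So we may assume that $m=1$, or that $m=2$ and the two weights are $C$ and $-C$.

### The case $C=1$

If $m=1$, then $v$ is a generator of $\tau$, because $-v\notin\sigma$. The star criterion applies with $\Sigma=\sigma$.

If $m=2$, then $v=c-c'$ for two generators $c,c'$ of $\tau$, and we argue as in [Ka]. The image $\bar\tau$ in $N/\mathbb Zv$ is basic. A halving of $\bar\tau$ along an edge not containing $\bar c$ lifts directly. For an edge $\bar c\bar b$, halve along $c'b$, and then halve the half containing $b$ along $cb$. The face $\{c,c',b\}$ is replaced by
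$$\{c,\ c',\ c'+b\},\qquad\{c,\ c+b,\ c'+b\},\qquad\{b,\ c+b,\ c'+b\}.$$
Each piece has two generators differing by $v$ and projects onto a half of $\bar\tau$.

By (H), we may therefore assume $\bar\sigma\succeq\bar\tau$. Replacing $c$ by $v$ gives a basic cone $\tau'\subseteq\sigma$ of which $\tau$ is a half. Lemma 12 gives $\sigma\succeq\tau'\succeq\tau$.

### The case $C\ge2$

Replacing $v$ by $-v$ does not change complexities, so let $c$ be the generator of weight $C$. If $m=2$, let $c'$ be the generator of weight $-C$. Let $W$ be the span of the remaining generators.

Call a basic cone *attached* if it satisfies two conditions:

- it has $n-m$ generators in $W$, whose weights have absolute value less than $C$;
- its other generators are congruent modulo $W$ to $c$ and, if $m=2$, to $c'$.

We keep the names $c,c'$ for the latter generators. They have weights $C$ and $-C$. The face in $W$ is the *foot*. The cone is *normalized* if its foot weights lie in $(-C,0]$.

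Suppose a foot generator $a$ has $w_a>0$, and halve along $ca$. Substituting $c+a$ for $a$ gives a cone of smaller complexity. Substituting $c+a$ for $c$ gives an attached cone with the same foot, in which $w_a$ becomes $w_a-C$. We call the passage to this second half *pushing $c$ along $a$*. Likewise, if $m=2$ and $w_a<0$, we can push $c'$ along $a$, which replaces $w_a$ by $w_a+C$. By induction on complexity, we may push freely when proving that $\tau$ is good.

Pushes normalize any attached cone. Halving a normalized cone along an edge of its foot gives two attached cones, since the difference of two foot weights has absolute value less than $C$. Alternating these operations proves:

**(F)** *Given any dissection of the foot of $\tau$, it suffices to treat normalized attached cones in $\tau$ whose feet are pieces of that dissection.*

**Subcase $m=1$.** Let $\ell$ be the integral form with kernel $W$ and $\ell(c)=1$. Then $\ell(v)=C$, so Lemma 11 applies to $\sigma$. Consider the resulting pieces that lie in $\{\ell\ge0\}$ and have a facet in $W$. They are attached. Their feet cover the foot of $\tau$, because the other pieces on that side meet $W$ in faces of smaller dimension.

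By (H) and (F), assume that $\tau$ is normalized and that its foot $\phi$ satisfies $\phi_0\succeq\phi$, where $\phi_0$ is the foot of one such piece. Starting from that piece, follow the halvings from $\phi_0$ to $\phi$, normalizing before each one and at the end. We obtain a normalized attached cone $\tau'=\phi\cup\{\tilde c\}$ with $\sigma\succeq\tau'$.

Comparing the expansions of $v$ in $\tau$ and $\tau'$ gives
$$C(c-\tilde c)=\sum_{a\in\phi}(w'_a-w_a)\,a .$$
So $w'_a\equiv w_a\pmod C$. Both lie in $(-C,0]$, so they are equal. Hence $c=\tilde c$ and $\sigma\succeq\tau$.

**Subcase $m=2$.** By Lemma 10, subdivide $\sigma$ so that $\sigma\cap W$ is a union of cones. By (H) and (F), assume that the foot $\phi$ of $\tau$ is obtained by halvings from one of these cones. Performing those halvings as ordinary edge subdivisions gives a subdivision $\Sigma$ of $\sigma$ with $\phi\in\Sigma$.

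Since $v$ is primitive and $C\ge2$, some generator $a$ of $\phi$ has nonzero weight. Each push along $a$ reverses the sign of this weight. So we can push $c$ and $c'$ alternately along $a$ as often as we wish. It therefore suffices to prove, for one $k$, that
$$\tau_k=\phi\cup\{c+ka,\ c'+ka\}$$
is good.

Choose a linear form $h$ with $h(a)=1$, and let bars denote images modulo $a$. The closed star of $a$ in $\Sigma$ has the form
$$\{x:\ \bar x\in\bar\sigma,\ \ h(x)\ge g(\bar x)\},$$
where $g$ is continuous and piecewise linear on the convex cone $\bar\sigma$. In particular, $g$ is Lipschitz.

Take $x=p+\alpha(c+ka)+\beta(c'+ka)$ with $p\in\phi$ and $\alpha,\beta\ge0$. Since $p$ lies in the star,
$$h(x)-g(\bar x)\ge(\alpha+\beta)(k-K)$$
for a constant $K$ independent of $x$ and $k$. For $k\ge K$, the cone $\tau_k$ therefore lies in the star, and the star criterion applies. This completes both inductions.

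To win Karu's game, the first player follows the dissection of $\tau$ until a piece $\rho$ is reached. If its interior is disjoint from $\sigma$, the game is won. Otherwise the first player halves $\sigma$ along a sequence leading to $\rho$. The second player either follows that sequence to $\rho$ or chooses a half whose interior is disjoint from $\rho$. ∎
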